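\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb,geometry}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{definition}[thm]{Definition}
\newtheorem{quest}[thm]{Question}
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\HH}{\mathbb H}
\newcommand{\E}{\mathbb E}
\newcommand{\cA}{\mathcal A}
\newcommand{\cC}{\mathcal C}
\newcommand{\cG}{\mathcal G}
\newcommand{\cM}{\mathcal M}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Bx}{Box}

\title{Periodicity of Gibbs measures in planar models with mirror symmetry}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
In two dimensions an interface is expected to wander, so that no Gibbs measure can record its position. This is known for the Ising and Potts models and, perturbatively, at low temperature. We prove it for every bounded, mirror-symmetric, nearest-neighbour interaction on the square or triangular lattice, with arbitrary spins and at every temperature: all Gibbs measures are periodic. Hard constraints are allowed if some spins are compatible with all others. Consequently, the planar XY model has a unique Gibbs measure at every temperature. For the loop $O(n)$ model with integer $n$, every Gibbs measure is periodic, the Gibbs measure is unique for small edge weight, and the ordered regime at large $n$ has exactly three extremal Gibbs measures. This answers, for integer $n$, two questions of Duminil-Copin, Peled, Samotij and Spinka.
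\end{abstract}

\maketitle

\section{Introduction}

Once a lattice model is known to have several phases, the next task is to list all of its Gibbs measures. In three dimensions the list may be long: Dobrushin~\cite{Dob} found Gibbs measures of the Ising model in which a flat interface sits at a prescribed height. In the plane an interface is a curve, and it should fluctuate too much to be seen. How much of this has been proved depends on the model.
\begin{itemize}
\item For the Ising model, Aizenman~\cite{Aiz} and Higuchi~\cite{Hig} showed that every Gibbs measure is a mixture of the two pure phases. The theorem has been extended to related monotone models~\cite{GH} and to the Potts model~\cite{CDIV,GM23}. These proofs rest on correlation inequalities.
\item For general interactions with finitely many periodic ground states and a Peierls condition, Dobrushin and Shlosman~\cite{DS85} proved that all Gibbs measures are periodic at sufficiently low temperature.
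\item For the spin $O(n)$ model with $n\ge2$, all Gibbs measures are invariant under rotations of the spins~\cite{DS75}. For the XY model ($n=2$), Bricmont, Fontaine and Landau~\cite{BFL} proved uniqueness among translation-invariant Gibbs measures. For $n\ge3$, exponential decay of spin correlations at all temperatures was proved recently~\cite{OAI,DHY}. To our knowledge, the existence of non-periodic Gibbs measures has remained open, even for the XY model.
\item For the loop $O(n)$ model, Duminil-Copin, Peled, Samotij and Spinka~\cite{DPSS} constructed one Gibbs measure in a dilute regime and three in an ordered regime. They asked whether there are other extremal ones, and identified the fluctuation of interfaces as the main obstacle. Uniqueness is known at $n=2$, $x=1$~\cite{GM21}, and translation-invariant measures with $1\le n\le2$ are studied in~\cite{GHZ}.
\end{itemize}

These models share a symmetry, which we now isolate. The lattice is either $\Z^2$ or the triangular lattice $\T$. A \emph{mirror} is a straight line through a site which is parallel to an edge or, on $\Z^2$, to a diagonal. The mirrors cut the plane into congruent triangles, called \emph{cells}. On $\T$ these are the faces. On $\Z^2$ they are the quarters of faces, each containing one edge. Let $\Lambda$ be the lattice of translations in the group generated by the reflections in the mirrors. On $\Z^2$ it is the even sublattice. On $\T$ it is the sublattice of index three which preserves a proper $3$-colouring.

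\begin{definition}
A \emph{mirror model} consists of a standard probability space $(\Sigma,\lambda)$ of spins and, for each cell, a measurable weight depending on the spins at the sites of that cell, such that:
\begin{enumerate}
\item the family of weights is invariant under reflection in every mirror;
\item for some symmetric set of \emph{allowed} pairs of spins and some $\kappa\ge1$, a weight vanishes if two adjacent sites of the cell carry a pair which is not allowed, and lies in $[1/\kappa,\kappa]$ otherwise;
\item there is a set $\Sigma_0$ with $\lambda(\Sigma_0)>0$ of \emph{safe} spins, which are allowed next to every spin.
\end{enumerate}
A \emph{Gibbs measure} is a probability measure on configurations with only allowed pairs, under which the spins in any finite set, given all others, have a density with respect to the product of $\lambda$ proportional to the product of the weights.
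\end{definition}

Every bounded symmetric nearest-neighbour interaction gives a mirror model, with $\Sigma_0=\Sigma$. This covers the spin $O(n)$, clock, Blume--Capel and Ashkin--Teller models, and the Potts model with either sign of the coupling. The hard-core and Widom--Rowlinson models are also included, the vacant state being safe. So are nearest-neighbour models on the hexagonal lattice $\HH$, after adding an inert spin in each face.

\begin{quest}\label{q}
Can a mirror model have a Gibbs measure which is not periodic?
\end{quest}

We show that it cannot. No assumption is made on the temperature, the number of phases or the decay of correlations.

\subsection{Results}

\begin{thm}\label{thm:main}
Every Gibbs measure of a mirror model is invariant under $\Lambda$.
\end{thm}

The lattice $\Lambda$ cannot be enlarged, as the Ising antiferromagnet on $\Z^2$ and the hard-hexagon model on $\T$ show. The theorem reduces the classification of Gibbs measures to that of periodic ones, which is often known or much easier. Here are two cases.

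\begin{thm}\label{thm:xy}
For every $\beta\ge0$, the XY model on $\Z^2$, with spins $\sigma_v\in\mathbb S^1$ and edge weights $\exp(\beta\langle\sigma_u,\sigma_v\rangle)$, has exactly one Gibbs measure.
\end{thm}

A \emph{loop configuration} is a subgraph of $\HH$ with all degrees even. In the loop $O(n)$ model with edge weight $x$, the configuration in a finite domain, given the configuration outside, has probability proportional to $x^{\#\text{edges}}n^{\#\text{loops}}$, where one counts the edges in the domain and the finite loops meeting it. Gibbs measures are defined by this rule, as in~\cite{DPSS}, and may a priori contain infinite paths. We identify the faces of $\HH$ with the sites of $\T$.

\begin{thm}\label{thm:loop}
There are $c_0,C_0>0$ such that the following holds for every integer $n\ge1$ and every $x\in(0,\infty)$.
\begin{enumerate}
\item[(a)] Every Gibbs measure of the loop $O(n)$ model is invariant under $\Lambda$.
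\item[(b)] If $x\le c_0$ and $nx^6\le c_0$, there is exactly one Gibbs measure.
\item[(c)] If $n\ge C_0$ and $nx^6\ge C_0$, every Gibbs measure is a mixture of the three ordered measures constructed in~\cite[Theorem~1.7]{DPSS}.
\end{enumerate}
\end{thm}

Parts (b) and (c) settle, for integer $n$, the questions on uniqueness and extremality in~\cite[Section~4]{DPSS}.

\subsection{Overview of the proof}

Mirror symmetry lets one fold a configuration: go down one row, come back up, and continue. This inserts two rows, and its average cost turns out to be bounded however long the rows are. The computation is the following lemma, in which $S$ denotes entropy. Its last assertion is due to Sa\u{g}lam~\cite{Sag}.

\begin{lemma}\label{lem:pleat}
Let $B$ be a bounded, non-negative, symmetric kernel on a finite measure space. Let $X_0,\dots,X_s$ be a Markov chain with bounded densities and $\E|\log B(X_{t-1},X_t)|<\infty$ for all $t$, and put
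\[
\Phi_t:=2\,\E\log B(X_{t-1},X_t)+S(X_{t-1}\mid X_t)+S(X_t\mid X_{t-1}).
\]
Then
\begin{equation}\label{eq:chain}
\sum_{t=1}^s\E\log B(X_{t-1},X_t)+S(X_0,\dots,X_s)=\tfrac12S(X_0)+\tfrac12S(X_s)+\tfrac12\sum_{t=1}^s\Phi_t .
\end{equation}
Insert a \emph{pleat} at $t$: after $X_t$ take one step of the reversed chain and one step of the chain, and then continue as before. This adds $\Phi_t$ to the left-hand side. Moreover, if $u,v\ge0$ are bounded unit vectors and $s'\ge s\ge1$ have the same parity, then
\begin{equation}\label{eq:saglam}
\langle u,B^{s'}v\rangle\ge\langle u,B^sv\rangle^{s'/s}.
\end{equation}
\end{lemma}
\begin{proof}
The first two claims are the chain rule, applied forwards and backwards. For the last, take the chain with density proportional to $u(x_0)\prod B(x_{t-1},x_t)\,v(x_s)$. Jensen's inequality gives $\E\log u(X_0)+\frac12S(X_0)\le0$, and likewise for $v$, so $\log\langle u,B^sv\rangle\le\frac12\sum\Phi_t$. Insert $(s'-s)/2$ pleats where $\Phi_t$ is largest, and use the result as a trial law for $\langle u,B^{s'}v\rangle$.
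\end{proof}

If rows could also be \emph{removed} at bounded cost, one could translate a large region at bounded cost, and invariance would follow. Our main lemma, Lemma~\ref{lem:main}, makes removal possible. It says that a step up and a step down from a typical row have comparable laws.

If the main lemma failed, pleats inserted at random heights could be located afterwards, so each would gain a large amount of entropy. This reasoning is modelled on Kesten's pattern and ratio theorems~\cite{Kes}. To obtain a contradiction, the lengthened system must be fitted back into its original boundary. The advantage is that, at scale $R$, errors of order $o(R)$ are now affordable. At this precision long segments decouple, and any folding of a triangulated picture gives a trial law, much as in chessboard estimates~\cite{FILS}. Rows are then removed by approximating a power of the transfer operator by a polynomial of lower degree.

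\subsection{Notation}

We write $X_A$ for the spins on $A$. Entropy is taken relative to the product of $\lambda$, so $S\le0$, and $I(\cdot:\cdot\mid\cdot)$ is mutual information. For a union of cells $P$, let $Z_P(x)$ be the partition function with boundary spins $x$. Fix $*\in\Sigma_0$. To \emph{freeze} a spin is to set it to $*$. We use three standard facts (see~\cite{Geo} for background).

\begin{enumerate}
\item[(F1)] Fixing one more spin, to any value allowed by its fixed neighbours, changes a partition function by a factor of at most $C$. Indeed, one may replace the spin and its free neighbours by safe spins. Hence, under a Gibbs measure, $k$ spins have conditional entropy in $[-Ck,0]$ given any others, and carry at most $Ck$ information about any others.
\item[(F2)] We multiply the weights by a constant so that the pressure is zero. Then $|\log Z_P|\le C|\partial P|$. This follows by comparison with a $\Lambda$-invariant Gibbs measure, under which the entropy of a set, conditioned on its complement or not, is proportional to its volume up to a boundary term.
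\item[(F3)] The \emph{free energy} $F(Q):=\E_Q\log(\text{weight})+S(Q)$ of a law $Q$ of the free spins is at most $\log Z$, with equality for the Gibbs law.
\end{enumerate}

The strip between consecutive parallel mirrors is a \emph{layer}. A vector perpendicular to a mirror lies in $\Lambda$ exactly when it crosses an even number of layers. Having chosen a direction of mirrors, we call it horizontal and call these mirrors \emph{rows}. A \emph{rectangle} is the region between two rows, with the spins outside a vertical strip frozen. Heights are counted in layers.

In a rectangle or a cylinder, the weight of one layer defines a transfer kernel $B$. By mirror symmetry it is symmetric, as a kernel on the disjoint union of the configuration spaces of even and odd rows. By (F2), $\|B\|\le C$.

\subsection{Organization of the article}
Section~\ref{sec:lemma} proves the main lemma and Section~\ref{sec:thms} deduces the theorems. Section~\ref{sec:open} lists open questions. The decoupling of long segments is proved in Appendix~\ref{app}, independently of the rest.

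\section{Windows, galleries and pleats}\label{sec:lemma}

\subsection{Definitions}

For a segment $e$ of a mirror, let $\Bx(e,\ell)$ be the set of sites less than $\ell$ layers from the mirror whose orthogonal projection lies in $e$. Let $Y_e$ denote the spins on its outer boundary.

\begin{lemma}\label{lem:info}
There is a function $\delta(m)\to0$ such that, if $e$ has length $m$ and a probability measure has the Gibbs property in $\Bx(e,m)$, then $I(X_e:Y_e)\le\delta(m)\,m$.
\end{lemma}

We work at a large scale $R$. The lengths $r$ and $L$ below are asymptotically fixed fractions of $R$, and $m$ is a large constant. We write $o(R)$ for a quantity whose ratio to $R$ vanishes as $R\to\infty$ and then $m\to\infty$, with those fractions fixed. The constants $c,C$ do not depend on the fractions or on $m$.

A \emph{windowed law} $p$ on a segment of length $O(R)$ is a law of the following kind. Some disjoint, non-adjacent subsegments of length at most $\sqrt R$, the \emph{windows}, carry independent allowed configurations, with density at most $C$ per site. The remaining $o(R)$ sites, including those near the ends, are frozen. We write $S(p)$ for the total entropy of the windows. When a segment is subdivided, we freeze the windows at the points of division. By (F1), this changes the quantities below by $o(R)$.

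A polygon $P$ is \emph{dressed} if each of its sides $e$ carries a windowed law $p_e$ or is entirely frozen. Its \emph{deficiency} is
\[
\Delta(P):=-\E\log Z_P-\tfrac12\sum_eS(p_e),
\]
with the sides sampled independently. The same definition applies to a cylinder or a torus.

A \emph{triangle} is always bounded by mirrors. It is therefore similar to a cell, and its repeated mirror images tile the plane. We call such a tiling a \emph{grid}. The vertices of a grid have three types, preserved by the reflections.

\begin{lemma}\label{lem:def}\leavevmode
\begin{enumerate}
\item[(a)] If a region is tiled by dressed polygons whose laws agree on common sides, then $\Delta(\mathrm{region})\le\sum_P\Delta(P)+Cf$, where $f$ is the number of frozen sites on inner edges.
\item[(b)] Always $|\Delta(P)|\le C|\partial P|$. For a triangle, $\Delta\ge-o(R)$. For a rectangle of height $h$, $\Delta\ge-Ch-o(R)$.
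\end{enumerate}
\end{lemma}
\begin{proof}
For (a), sample the inner edges independently, fill each tile according to its Gibbs law, and use (F3) and (F1). The first bound in (b) follows from (F2). For the others, tile a large region by mirror images of $P$, stacked vertically in the case of a rectangle. Apply (a) and the first bound, divide by the number of tiles, and let this number tend to infinity.
\end{proof}

A Gibbs measure dresses a tiling in the following way. Along each edge, at distance $Cm$ from its ends, place consecutive windows $w$ of length $m$, with bounded gaps, so that all the boxes $\Bx(w,m)$ are disjoint and non-adjacent. Let $Y$ be the collection of all the $Y_w$. Given $Y$, the windows are independent, and their conditional laws define a random windowed law on each edge. The next lemma says that this loses nothing.

\begin{lemma}\label{lem:cut}
Consider a tiling by boundedly many polygons of perimeter $O(R)$.
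\begin{enumerate}
\item[(a)] If all edges are dressed by a Gibbs measure, then
\begin{equation}\label{eq:cut}
\E\sum_P\Delta(P)\le\E\,\Delta(\mathrm{region})+o(R).
\end{equation}
If some outer sides are frozen instead, add $C$ times their length.
\item[(b)] Let the region be a torus, or a rectangle whose top and bottom carry given laws with windows of length $m$. Sample the boundary, and then the interior according to its Gibbs law. Use this measure to dress the inner edges, with windows of length $\sqrt R$, and keep the given laws on the boundary. Then~\eqref{eq:cut} holds.
\end{enumerate}
\end{lemma}
\begin{proof}
For the sampled spins, the Gibbs property gives
\[
\E\log Z_{\mathrm{region}}=\sum_P\E\log Z_P+S(\text{inner edges}\mid\text{boundary}).
\]
The last term is at most the sum of the entropies of the inner windows. By Lemma~\ref{lem:info} this is at most $\sum_{e\text{ inner}}\E S(p_e)+o(R)$. Freezing the sites outside the windows costs $o(R)$. This proves (a), and (b) for the torus.

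For the rectangle, let $X^-,X^+$ be the bottom and top rows. Given $Y$, they are independent of the inner windows, but their law may have changed. Let $X'$ be the row $\sqrt R$ layers above the bottom. Given $X^+$, it makes $X^-$ and $Y$ conditionally independent. Cover $X'$ by windows of length $\sqrt R$. Their boxes avoid $Y$, so Lemma~\ref{lem:info} gives
\[
I(X^-:Y\mid X^+)\le I(X':Y\mid X^+)\le C\delta(\sqrt R)R+C\sqrt R .
\]
The same holds with $X^-$ and $X^+$ exchanged. As they are independent, $J:=I(X^-,X^+:Y)$ is at most twice this bound. By (F1), changing one boundary window changes $\sum_P\log Z_P$ by at most $Cm$. The bounded differences inequality and the entropy inequality~\cite{BLM} then show that restoring the given boundary laws changes the expectation by at most $C\sqrt{mRJ}=o(R)$.
\end{proof}

Consider a cylinder of circumference $O(R)$ and a height $h$ of order $r$, such that the corresponding torus is tiled by a grid of boundedly many triangles. Lemmas~\ref{lem:def}(b) and~\ref{lem:cut}(b) give $\log\tr B^h\le o(R)$. Hence, by (F3), a row $X$ with a windowed law $p$ satisfies
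\begin{equation}\label{eq:trace}
\E\log B^h(X,X)\le-S(p)+o(R),\qquad\text{and}\qquad h\log\|B\|\le o(R).
\end{equation}
For a rectangle of the same width, the first bound holds with an extra term $Ch$.

\subsection{Statement of the main lemma}

A \emph{random triangle} is bounded by three independent mirrors of given directions, each uniform among $cR$ consecutive ones. We require that its sides always have length at least $cR$ and that it lies within distance $CR$ of the origin. Constants may depend on these two constants.

Choose one side as the top. Let $t$ be its row and let $\Gamma_1,\Gamma_2$ be the mirrors of the other two sides. Fix a row at distance $R$ above the range of $t$, and let $\cG$ denote the spins on the boundary of the larger triangle formed by this row, $\Gamma_1$ and $\Gamma_2$.

Let $\nu$ be a Gibbs measure and let $X_s$ denote the spins in row $s$. Let $P^\pm_\rho$ be the joint law of the triangle, of $\cG$, and of the pair $(X_t,X_{t\pm1})$, where we keep only the sites which project onto the top side at distance more than $\rho$ from its ends. Reflection in row $t$ places $P^+_\rho$ and $P^-_\rho$ on the same space.

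\begin{lemma}\label{lem:main}
For every $\eta>0$ there are $K$ and $\rho$ such that, for all large $R$ and all events $A$,
\[
P^-_\rho(A)\le\eta+KP^+_\rho(A)\qquad\text{and}\qquad P^+_\rho(A)\le\eta+KP^-_\rho(A).
\]
\end{lemma}

\subsection{Folding and compressing galleries}

From now on, $r$ is a multiple of a suitable fixed integer, so that all the grids below consist of mirrors and all the heights below are even integers.

\begin{lemma}\label{lem:compress}
Let a cylinder of height $W\ge r$ and circumference $O(R)$ be tiled by boundedly many triangles of a grid with horizontal lines $r$ layers apart. Suppose that it is dressed with total deficiency at most $r^2/(256W)$. Let $h\in\{r/2,r\}$. Then a rectangle of height $h$, whose bottom and top carry the laws of two facing arcs of the bottom and top of the cylinder, has deficiency at most $Cr+o(R)$.
\end{lemma}
\begin{proof}
Let $X\sim p$ and $X'\sim p'$ be the bottom and top rings, and put $D_0:=r^2/(256W)$. By Lemma~\ref{lem:def}(a),
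\begin{equation}\label{eq:ring}
\E\log B^W(X,X')\ge-\tfrac12S(p)-\tfrac12S(p')-D_0-o(R).
\end{equation}
By (F1) and the Efron--Stein inequality, the logarithms of $B^W(X,X')$, $B^h(X,X')$, $B^{h/2}(X,X)$ and $B^{h/2}(X',X')$ have variance $O(R^{3/2})$. Fix a sample for which all four are within $o(R)$ of their means.

Put $a:=B^{h/4}(X,\cdot)$ and $b:=B^{h/4}(X',\cdot)$, and let $u,v$ be the corresponding unit vectors. Let $\bar B:=B/\max(1,\|B\|)$. Since $\|a\|^2=B^{h/2}(X,X)$, the bounds~\eqref{eq:trace} and~\eqref{eq:ring} give
\begin{equation}\label{eq:uv}
\langle u,\bar B^{W-h/2}v\rangle\ge e^{-D_0-o(R)},\qquad \|a\|\|b\|\ge e^{-o(R)}B^W(X,X').
\end{equation}

Next we use the identity $z^j=\E\,\mathsf T_{|\xi_j|}(z)$, where $\mathsf T_i$ are the Chebyshev polynomials and $\xi$ is a simple random walk~\cite{Car}. Take $j:=W-3h/4$ and discard the terms of degree above $d:=h/4$. What remains is an even polynomial of degree at most $d$, whose coefficients have absolute sum at most $3^d$. On $[-1,1]$ it differs from $z^j$ by at most $2e^{-d^2/2W}\le2e^{-2D_0}$.

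Multiply this approximation by $z^{h/4}$ and apply it to $\bar B$. As $D_0$ is of order $R$, the error is negligible in~\eqref{eq:uv}. So some even $s\in[h/4,h/2]$ satisfies $\langle u,\bar B^sv\rangle\ge e^{-Cr}$. By~\eqref{eq:saglam}, $\langle u,\bar B^{h/2}v\rangle\ge e^{-2Cr}$. Therefore
\[
B^h(X,X')=\langle a,B^{h/2}b\rangle\ge e^{-2Cr-o(R)}B^W(X,X').
\]
By the choice of the sample and~\eqref{eq:ring}, the cylinder of height $h$ has deficiency at most $Cr+o(R)$.

Finally, freeze two vertical cuts, at a cost $Cr$. This splits the cylinder into the desired rectangle and another one, whose deficiency is at least $-Cr-o(R)$ by Lemma~\ref{lem:def}(b).
\end{proof}

In a grid, the strip between two consecutive lines parallel to a shortest side is a chain of triangles, each sharing an edge with the next. A finite piece $T_0,\dots,T_N$ of this chain is a \emph{gallery}. It has two long sides and two end edges.

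\begin{prop}\label{prop:gallery}
Consider a gallery $T_0,\dots,T_N$ of width $r$.
\begin{enumerate}
\item[(a)] If it is dressed with total deficiency at most $cr$, then the rectangle of height $r/2$ between the facing parts of its long sides, with the same laws, has deficiency at most $Cr+o(R)$.
\item[(b)] There is $c(N)>0$ with the following property. Let $\alpha$ and $\beta$ be two dressings which agree on the end edge of $T_0$, each with total deficiency at most $c(N)r$. View the gallery as a single polygon, with the law from $\alpha$ on one long side and the law from $\beta$ on the other. Then its deficiency is at most $Cr+o(R)$.
\end{enumerate}
The constants $c$ and $C$ do not depend on $N$.
\end{prop}
\begin{proof}
Call a map between grid vertices a \emph{folding} if it preserves types and sends triangles to triangles. On each triangle it is induced by a symmetry of the model. So a folding into a dressed gallery dresses its domain, each triangle having the deficiency of its image. We construct cylinders in this way and apply Lemma~\ref{lem:compress}.

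In the infinite strip containing the gallery, order the vertices of each type along the strip. The typewise minimum of $T_i$ and $T_j$ is $T_{\min(i,j)}$, and likewise for the maximum. Hence the pointwise minimum and maximum of two foldings into the strip are foldings, as for height functions~\cite{Thu}. We combine three foldings of the whole grid:
\begin{itemize}
\item $g$, which folds the plane onto the strip like an accordion;
\item $g_0$, which sends every triangle to $T_0$;
\item $g_1$, which sends a vertex $v$ to the vertex of the same type in $T_{k(v)}$, where $k(v):=\max(0,N-\operatorname{dist}(v,\text{gallery}))$ and the distance is that of the grid.
\end{itemize}
The last is a folding because $k$ takes at most two consecutive values on a triangle, and $T_k,T_{k+1}$ differ in a single vertex. Now
\[
f:=\min(\max(g,g_0),g_1)
\]
is the identity on the gallery and equals $g_0$ at distance $N$ or more from it.

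For (a), restrict $f$ to the strip. It equals $g_0$ before $T_0$, and after $T_N$ it runs back through the gallery, using each triangle a bounded number of times. The strip can thus be closed into a cylinder of height $r$ which contains the gallery and has total deficiency at most $Ccr+o(R)$. For small $c$, Lemma~\ref{lem:compress} applies with $h=r/2$.

For (b), take a cylinder made of an odd number of grid strips, with height and circumference sufficiently large in terms of $N$. Place a copy of the gallery in the bottom strip and its vertical translate in the top strip. Dress the lower half by $f$ and $\alpha$, and the upper half by $f$ and $\beta$. Near the middle, every triangle is mapped to $T_0$. The two dressings of $T_0$ share an edge, so we may pass from one to the other by declaring each vertex of the remaining type to belong to $\alpha$ or to $\beta$ according to its height.

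The number of triangles is bounded in terms of $N$, and each has deficiency at most $c(N)r+o(R)$. For small $c(N)$, Lemma~\ref{lem:compress} applies with $h=r$. The two ends of the gallery add $Cr$, by Lemma~\ref{lem:def}.
\end{proof}

\subsection{Comparing slabs}\label{sec:slabs}

Let $M\equiv2\pmod4$ be large and put $L:=(M/2+2)r$. The ratio $L/R$ will be small in terms of $M$. Divide the range of $t$ into slabs of $L$ layers, bounded by rows through points of $\Lambda$. We discard the incomplete slabs, which have probability $O(L/R)$, and number the rows of the slab containing $t$ from $0$ to $L$.

Let $\cA_L$ be a rectangle between rows $0$ and $L$, of width $CR$, extending well beyond $\Gamma_1$ and $\Gamma_2$. We take its width to be a multiple of the period of the grids used in~\eqref{eq:trace}. The measure $\nu$ dresses its bottom and top with laws $p_0,p_L$. Let $\cA_{L+r}$ be the rectangle with $r$ more layers and the same two laws.

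Expectations now include the choice of the slab and of $\Gamma_1,\Gamma_2$. Put
\[
D:=\E\,\Delta(\cA_L),\qquad \sigma:=\tfrac12\E\big(S(p_0)+S(p_L)\big).
\]
There are at least $cR/L$ slabs, and their union has perimeter $O(R)$. So Lemmas~\ref{lem:def}(b) and~\ref{lem:cut}(a) give
\begin{equation}\label{eq:D}
D\le CL+o(R).
\end{equation}

The first comparison says that rows can be removed in bulk at bounded cost per row.

\begin{prop}\label{prop:short}
$D\le\E\,\Delta(\cA_{L+r})+C\frac rL\,\E\,\Delta(\cA_{L+r})+Cr+o(R)$.
\end{prop}
\begin{proof}
Tile $\cA_{L+r}$ by horizontal galleries of width $2r$, with a leftover piece of perimeter $O(r)$ at each end of each. Dress the tiling as in Lemma~\ref{lem:cut}(b). Choose the horizontal strip whose total deficiency $\Delta_0$ is smallest. Then $-Cr-o(R)\le\Delta_0$, and $\Delta_0$ is at most the average over the strips.

Scan this strip from left to right. Close a gallery just before its total deficiency would exceed the threshold of Proposition~\ref{prop:gallery}(a), skip one triangle, and continue. This produces at most $C(\Delta_0+Cr)/r$ galleries.

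Now halve the height of the strip, keeping the laws on its top and bottom. Each gallery yields a rectangle of deficiency at most $Cr+o(R)$. The gaps between these rectangles have perimeter $O(r)$. By Lemma~\ref{lem:def}, the new strip has deficiency at most $C(\Delta_0+Cr)+o(R)$. Together with the other strips it tiles $\cA_L$. The claim follows from Lemma~\ref{lem:def}(a) and~\eqref{eq:cut}.
\end{proof}

The second comparison places $\nu$ inside $\cA_L$, whose sides, unlike $\Gamma_1$ and $\Gamma_2$, look the same at all heights. For $i=1,2$, let $\Gamma_i'$ be the first mirror parallel to $\Gamma_i$, on its inner side and more than $m$ layers from it, which meets row $0$ at a point of $\Lambda$. Let $\cG'$ denote the spins of $\nu$ on the top and bottom of $\cA_L$ and on $\Gamma_1,\Gamma_2$ between these rows.

Given $\cG'$, define a law $Q$ on the interior of $\cA_L$, with boundary rows $X_0,X_L$, as follows. On and between $\Gamma_1'$ and $\Gamma_2'$ use $\nu(\cdot\mid\cG')$. Fill in the rest according to the Gibbs law of $\cA_L$.

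\begin{prop}\label{prop:screen}
If $L/R$ is small enough in terms of $M$, then $\E F(Q)\ge-D-\sigma-Cr-o(R)$.
\end{prop}
\begin{proof}
Take a grid containing row $0$ and $\Gamma_i'$, with shortest sides parallel to $\Gamma'_i$ and horizontal lines $r$ layers apart. Let $\cC_i$ be its gallery from row $0$ to row $L$ along the outer side of $\Gamma_i'$. It has $O(M)$ triangles and width comparable to $r$. The galleries $\cC_1,\cC_2$ cut $\cA_L$ into a middle part $\cM$ and two outer parts, whose union we denote by $\mathcal O$.

We dress this tiling twice. The dressing $\beta$ comes from $\nu$. The dressing $\alpha$ comes from $\cA_L$ with boundary laws $p_0,p_L$, as in Lemma~\ref{lem:cut}(b). They agree on rows $0$ and $L$.

\smallskip\noindent\textsc{Step 1: the galleries have small deficiency.}
Fix the slab. As $\Gamma_i$ varies, each position of $\cC_i$ has probability at most $C/R$, and these galleries belong to at most $Cr$ different grids. Up to $o(R)$, the expected deficiency of a triangle does not depend on the rest of the tiling. Apply Lemma~\ref{lem:cut} to each whole grid, and Lemma~\ref{lem:def}(b) to the unused triangles and to the leftover pieces at the ends of the slab. For either dressing, the expected total deficiency of $\cC_i$ is then at most
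\[
C(r/R)(D+CL)+o(R)\le CrL/R+o(R).
\]
The total is at least $-o(R)$. By Markov's inequality, if $L/R$ is small in terms of $M$, the hypothesis of Proposition~\ref{prop:gallery}(b) fails with probability at most $1/M$.

Call a \emph{seam} the polygon $\cC_i$ with $\alpha$ on one long side and $\beta$ on the other. Its deficiency is always at most $CL$, and $L/M\le r$. So every seam has expected deficiency at most $Cr+o(R)$.

\smallskip\noindent\textsc{Step 2: exchanging the middle parts.}
Consider $\cC_1\cup\cM\cup\cC_2$ with its boundary dressed by $\beta$. By Lemmas~\ref{lem:cut}(a) and~\ref{lem:def}(b), its expected deficiency is at least $\E\Delta_\beta(\cM)-o(R)$. It is also tiled by two seams and by $\cM$ dressed with $\alpha$. Hence
\[
\E\Delta_\beta(\cM)\le\E\Delta_\alpha(\cM)+Cr+o(R).
\]
Lemma~\ref{lem:cut}(b) gives $\E\Delta_\alpha(\mathcal O)+\E\Delta_\alpha(\cM)\le D+o(R)$. So the tiling of $\cA_L$ by $\mathcal O$ dressed with $\alpha$, two seams, and $\cM$ dressed with $\beta$ has expected total deficiency at most $D+Cr+o(R)$.

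Let $Z'$ be the partition function of $\cA_L$ when the spins of $\nu$ are imposed on rows $0,L$ and on $\Gamma':=\Gamma_1'\cup\Gamma_2'$. By Lemma~\ref{lem:def}(a), the last bound gives
\[
\E\log Z'+\E S(p_{\Gamma'})\ge-D-\sigma-Cr-o(R),
\]
where $p_{\Gamma'}$ is the law given by $\beta$. The boxes along $\Gamma'$ avoid the sites of $\cG'$, so $S(X_{\Gamma'}\mid\cG')\ge\E S(p_{\Gamma'})-o(R)$. Finally, $\E F(Q)=\E\log Z'+S(X_{\Gamma'}\mid\cG')$.
\end{proof}

\subsection{Proof of the main lemma}

Condition on $\cG'$, and replace $Q$ by the Markov chain on rows with the same laws of consecutive pairs. This does not decrease $F(Q)$. Define $\Phi_s$ for this chain as in Lemma~\ref{lem:pleat}. Apply~\eqref{eq:chain} to rows $r,\dots,L-r$, and (F3) and Jensen's inequality to the first and last $r$ layers. This gives
\[
F(Q)\le\log\|B^r(X_0,\cdot)\|+\log\|B^r(X_L,\cdot)\|+\tfrac12\sum_{r<s\le L-r}\Phi_s .
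\]
By~\eqref{eq:trace}, the first two terms have total expectation at most $-\sigma+Cr+o(R)$. Proposition~\ref{prop:screen} and~\eqref{eq:D} therefore yield
\begin{equation}\label{eq:cost}
\frac1M\,\E\sum_{r<s\le L-r}\Phi_s\ge-Cr-o(R).
\end{equation}

Divide the range $r<s\le L-r$ into $r/2$ blocks of $M$ rows. In each block, independently, insert one pleat at a uniformly chosen row. Let $\pi$ record the choices. The resulting configuration is a trial law for $\cA_{L+r}$. By Lemma~\ref{lem:pleat}, its free energy is
\[
F(Q)+\frac1M\sum_s\Phi_s+I(\pi:\text{configuration}).
\]
Let $G$ be the expectation of the last term. By (F3), Proposition~\ref{prop:screen} and~\eqref{eq:cost},
\[
\E\,\Delta(\cA_{L+r})\le D+Cr-G+o(R).
\]
In particular, the left-hand side is at most $CL+o(R)$. Comparing with Proposition~\ref{prop:short}, we obtain
\begin{equation}\label{eq:gain}
G\le Cr+o(R).
\end{equation}

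We now bound $G$ from below. Let $Q_s^\pm$ be the law of $(X_s,X_{s\pm1})$ under $Q$. Let $1/\varepsilon_s$ be the number of rows in the block of $s$ from $s$ onwards. Reveal $\pi$ one row at a time. Suppose that all the earlier pleats are known and that the pleat of the current block has not occurred before $s$, which has probability $1/(M\varepsilon_s)$. Then the position of $X_s$ in the pleated configuration is known. The pair formed by $X_s$ and the next row has law $Q^-_s$ if the pleat is at $s$, which has conditional probability $\varepsilon_s$, and law $Q_s^+$ otherwise. The chain rule gives
\[
G\ge\frac1M\,\E\sum_s\mathsf D_s,\qquad
\mathsf D_s:=\mathrm{KL}\big(Q_s^-\,\big\|\,(1-\varepsilon_s)Q_s^++\varepsilon_sQ_s^-\big).
\]
There are $Mr/2$ values of $s$. Choose $m$ so large that the error in~\eqref{eq:gain} is at most $r$ for large $R$. Then the average of $\E\mathsf D_s$ over $s$ is at most $C$, uniformly in $M$.

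Take $\rho:=Cm$ and restrict the pairs to the sites kept in $P^\pm_\rho$. This can only decrease $\mathsf D_s$. These sites lie between $\Gamma_1'$ and $\Gamma_2'$, where $Q$ agrees with $\nu(\cdot\mid\cG')$. Let $A_s$ be the set on which $dQ^-_s/dQ_s^+>\sqrt M$, including the singular part. If $\varepsilon_s\le M^{-1/2}$, then
\[
\mathsf D_s\ge Q_s^-(A_s)\log(\sqrt M/2)-1 .
\]
The row $t$ is uniform in its slab, so it lies in the range above and satisfies $\varepsilon_t\le M^{-1/2}$ except with probability $C/\sqrt M$. Given $\cG'$, the pairs are independent of $\cG$. Hence, for every event $A$,
\[
P^-_\rho(A)\le C/\log M+CL/R+\sqrt M\,P^+_\rho(A).
\]
Taking $M$ large and then $L/R$ small proves the first inequality. Reading the rows of the slab downwards proves the second. \qed

\section{Proofs of main theorems}\label{sec:thms}

\subsection{Moving the sides of a triangle}

Let $T$ be a random triangle. Let $T'$ be obtained by moving each of its sides perpendicularly through a fixed even number of layers. Let $x$ denote the spins of $\nu$ on the sides of $T$, with those within a large fixed distance $\rho$ of the corners frozen. Carry these spins along with the sides, freezing the remaining sites near the new corners. This defines $Z_{T'}(x)$. By (F1), changing $\rho$ affects it by a bounded factor.

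\begin{prop}\label{prop:move}
The variables $\log Z_{T'}(x)-\log Z_T(x)$ are tight as $R\to\infty$.
\end{prop}
\begin{proof}
We first move the top side by two layers. Condition on $\Gamma_1,\Gamma_2$ and $\cG$. Let $a_s(x)$ and $b_s(x)$ be the partition functions of the parts of the large triangle below and above row $s$, when this row carries $x$. Let $Z$ be the whole partition function, and put $\psi_s:=\log(a_s/b_s)$.

The increment $\zeta:=\psi_{t+1}(X_{t+1})-\psi_t(X_t)$ is tight. Indeed, let $\nu_s:=a_sb_s/Z$ be the density of $X_s$. Since $\|B\|\le C$, and the rows differ in length by $O(1)$,
\[
\E e^{\zeta/2}\le C\big\langle\sqrt{\nu_t},B\sqrt{\nu_{t+1}}\big\rangle\le C .
\]
Moreover $|\psi_s|\le CR$ by (F2). Averaging over $t$, the sum telescopes and gives $\E\zeta\ge-C$.

By (F1), the conditional densities of $P^+_\rho$ and $P^-_\rho$ at a pair $(y,x)$ are, up to factors depending only on $\rho$,
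\[
a_t(y)B(y,x)b_{t+1}(x)/Z\qquad\text{and}\qquad a_{t-1}(x)B(y,x)b_t(y)/Z,
\]
where the discarded spins are frozen. So $\log(dP_\rho^-/dP_\rho^+)$ is within a constant of
\[
\log a_{t-1}(x)-\log a_{t+1}(x)+\psi_{t+1}(x)-\psi_t(y).
\]
This expression changes by a bounded amount when $\rho$ changes. Lemma~\ref{lem:main} thus shows that it is tight under both laws, for every large fixed $\rho$.

There are two consequences. First, $P^+_\rho$ and $P^-_\rho$ are mutually contiguous: a sequence of events has vanishing probability under one if and only if it does under the other. Second, since $\zeta$ is tight, $\log(a_{t-1}/a_{t+1})$ is tight when evaluated at $X_{t+1}$, and by contiguity also when evaluated at $X_{t-1}$.

Shifting $t$ by one changes the law of the triangle by $o(1)$. So the proposition holds for a single move, up or down. In addition, the law of the carried spins $x$ and the law of the spins of $\nu$ on $\partial T'$, both taken jointly with the triangle and away from the corners, are mutually contiguous. A general $T'$ is reached by finitely many single moves. Contiguity is transitive and preserves tightness, so the general case follows.
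\end{proof}

\subsection{Periodicity}

\subsection*{Proof of Theorem~\ref{thm:main}}
Every Gibbs measure is a mixture of extremal ones, and two extremal Gibbs measures are equal or mutually singular~\cite[Chapter~7]{Geo}. So let $\nu$ be extremal. Let $z$ be a vector crossing two layers perpendicularly. Such vectors generate $\Lambda$, so it suffices to show that $\nu$ is absolutely continuous with respect to its translate by $z$.

Take a grid with sides of order $R$, in which some triangle $T_0$ contains the ball of radius $cR$ about the origin and has a side perpendicular to $z$. Randomize the grid by translating and dilating it, each of the three parameters being uniform among $cR$ admissible values. The three mirrors of any one triangle determine these parameters. Hence the law of each triangle near $T_0$ is at most a constant times a mixture of boundedly many laws of random triangles, and Proposition~\ref{prop:move} applies to it.

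Let $o$ be the vertex of $T_0$ opposite the side perpendicular to $z$. For a triangle $T$ containing $o$, let $u_T$ be the image of $z$ under the symmetry which fixes $o$ and takes $T_0$ to $T$. For other triangles let $u_T:=0$. All these vectors lie in $\Lambda$.

If $T_1,T_2$ are adjacent, then $u_{T_1}-u_{T_2}$ is perpendicular to their common edge. For edges containing $o$, this is because the two vectors are mirror images. For edges opposite $o$, it is because one vector is perpendicular to the edge and the other vanishes.

Let $U$ be a union of boundedly many triangles which contains in its interior all the triangles at $o$. Leave the boundary of $U$ in place. Translate each inner edge by the vector $u_T$ of one of its two triangles, choosing $z$ for the sides of $T_0$. The moved edges bound new triangles $T'$, which tile $U$ up to bounded neighbourhoods of the vertices. The triangle $T_0$ is translated rigidly by $z$. For any other $T$, the triangle $T'-u_T$ arises from $T$ by moving each side perpendicularly through a bounded even number of layers.

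Condition on the spins on $\partial U$. Let $x$ denote the spins on the inner edges, away from the vertices. Let $A$ be a local event, which depends only on the ball of radius $cR/2$ when $R$ is large. By (F1), the joint density of $x$ and $A$ is comparable to
\[
Z_U^{-1}\,Z_{T_0}(x;A)\prod_{T\ne T_0}Z_T(x),
\]
where $Z_{T_0}(x;A)$ is the partition function restricted to $A$. In the same way, the density of seeing $x$ on the moved edges, together with the translated event $A+z$, is comparable to
\[
Z_U^{-1}\,Z_{T_0}(x;A)\prod_{T\ne T_0}Z_{T'}(x).
\]
The constants do not depend on $A$ or $R$.

By Proposition~\ref{prop:move}, for each $\eta>0$ there is $K$ such that, for large $R$, the second expression is at least $1/K$ times the first, outside a set of grids and spins of probability $\eta$. Integrating,
\[
\nu(A)\le\eta+CK\,\nu(A+z)\qquad\text{for every local event }A.
\]
This extends to all measurable $A$ and gives the required absolute continuity. \qed

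\subsection{The XY and loop models}

\subsection*{Proof of Theorem~\ref{thm:xy}}
By~\cite{BFL}, the planar XY model has a unique translation-invariant Gibbs measure $\mu$, and $\mu$ is extremal among all Gibbs measures. Let $\nu$ be any Gibbs measure. By Theorem~\ref{thm:main}, the average of $\nu$ and its translate by $(1,0)$ is translation invariant, so it equals $\mu$. Extremality forces $\nu=\mu$. \qed

\subsection*{Proof of Theorem~\ref{thm:loop}}
(a) We use Nienhuis' dilute Potts model~\cite{Nie}. Each site of $\T$ is vacant or has one of $n^2$ colours, and adjacent occupied sites must have the same colour. A face with $0,1,2,3$ occupied sites has weight $1,\ xn^{-1/6},\ xn^{1/6},\ 1$, respectively. This is a mirror model, with the vacant state safe.

Sample a loop configuration from a Gibbs measure. By a fair coin, choose one of the two occupation patterns whose interfaces form this configuration. Independently, give each finite occupied cluster a uniform colour out of all $n^2$, and each infinite one a uniform colour out of the first $n$.

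Let $N_j$ count the faces with $j$ occupied sites. In a large box, the Euler characteristic of the occupied set is $(N_1-N_2)/6$ plus a boundary term. Each loop is the outer boundary of a finite cluster or the boundary of a hole. Hence, under a change of finitely many sites, the number of loops changes by the same amount as
\[
2\,\#\{\text{finite clusters}\}+\#\{\text{infinite clusters}\}-(N_1-N_2)/6,
\]
where only objects near the change are counted. The probabilities of the colours cancel the first two terms, leaving the face weights above. The restriction on infinite clusters is automatically inherited from the colours outside a finite set. So we have built a Gibbs measure of the dilute Potts model, and Theorem~\ref{thm:main} gives (a).

For the remaining parts, let $\nu$ be a Gibbs measure and let $H$ be a domain of diameter of order $R$ and perimeter $O(R)$. Constants written $C$ may now depend on $n$ and $x$. Changing the occupation of one hexagon changes a weight by a bounded factor. So the partition functions of $H$ under any two boundary conditions agree up to a factor $e^{CR}$.

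\smallskip
(b) Assume $x<1/2$. Suppose that infinite paths occur with positive probability. By (a) they have positive density. So, for some $\varepsilon>0$, the system $\gamma$ of paths joining boundary points of $H$ has total length at least $\varepsilon R^2$ with probability at least $\varepsilon$.

Given the boundary condition, a particular system of total length $\ell$ has probability at most $x^\ell e^{CR}$, and there are at most $2^\ell e^{CR}$ such systems. Summing over $\ell\ge\varepsilon R^2$ gives a contradiction.

Thus all components are finite. Given $\gamma$, the component of the origin in $H\setminus\gamma$ is a domain with vacant boundary conditions. It contains any fixed ball with probability tending to one as $H$ grows. By~\cite[Theorem~1.6]{DPSS}, if $x$ and $nx^6$ are below an absolute constant, the vacant measures have the same limit along every exhausting sequence of domains. Hence $\nu$ equals this limit.

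\smallskip
(c) We recall some notions from~\cite{DPSS}. Fix a proper $3$-colouring of the hexagons. A \emph{flower} is a hexagon surrounded by a loop of length six. A \emph{$\mathsf c$-garden} is the region enclosed by a circuit of hexagons avoiding the colour $\mathsf c$, such that all hexagons of colour $\mathsf c$ on its inner boundary are flowers. A domain enclosed by a circuit avoiding $\mathsf c$ has \emph{type} $\mathsf c$. Call a vertex \emph{exposed} if it lies inside no garden. We use three results of~\cite{DPSS}, valid for large $n$ and $nx^6$.
\begin{itemize}
\item Two gardens sharing an edge lie in a common garden, which can be taken of colour $\mathsf c$ if both have colour $\mathsf c$ (Lemmas~2.7 and~2.8).
\item In a domain of type $0$ with vacant boundary conditions, the probability that all boundary vertices, and at least $k$ vertices in total, are exposed is at most $e^{-k}$ (Lemma~2.10).
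\item The vacant measures on domains of type $\mathsf c$ converge, along every exhausting sequence, to the ordered measure $\mathbb P^{\mathsf c}$ (Theorem~1.7).
\end{itemize}

Suppose that exposed vertices occur under $\nu$. By (a), a domain $H$ of type $0$ contains $\varepsilon R^2$ of them with probability at least $\varepsilon$. Make vacant all hexagons outside $H$ or near its boundary, and then erase any flowers so created. This changes $O(R)$ hexagons in $H$ and creates no garden. The result has vacant boundary conditions, with all boundary vertices exposed. Therefore $\varepsilon\le e^{CR-\varepsilon R^2}$, which is false for large $R$.

So every vertex lies inside a garden, and by the first result so does every finite set. If $\nu$ is extremal, tail triviality gives a colour $\mathsf c$ such that almost surely every finite set lies inside a $\mathsf c$-garden. Consider the outermost $\mathsf c$-garden in a very large box which contains a given large ball. It is determined by its boundary flowers and the configuration outside it. Removing those flowers leaves domains of type $\mathsf c$ with vacant boundary conditions. By the third result, $\nu=\mathbb P^{\mathsf c}$. \qed

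\section{Discussion and open questions}\label{sec:open}

\subsection*{The hypotheses}
Some condition like the existence of safe spins is needed. At $x=\infty$ the loop $O(n)$ model has many frozen Gibbs measures~\cite{DPSS}. The proof also uses mirrors in at least three directions, so it does not cover general plaquette interactions on $\Z^2$. It would be interesting to know whether the axis reflections alone force periodicity.

\subsection*{Non-integer loop weight}
Theorem~\ref{thm:loop} is proved only for integer $n$, because the dilute Potts model needs an integer number of colours. The proofs of (b) and (c) use integrality only through (a).

\subsection*{The number of phases}
Theorem~\ref{thm:main} does not bound the number of extremal Gibbs measures. Is this number finite for every mirror model with finitely many spin values?

\subsection*{Rates}
Lemma~\ref{lem:info} is proved by compactness, so the argument gives no rate at which a finite-volume measure approaches its translates. An interface with diffusive fluctuations suggests a rate of order $R^{-1/2}$.

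\appendix
\section{Information across a mirror}\label{app}

Here we prove Lemma~\ref{lem:info}. Call a mirror \emph{even} if it is a $\Lambda$-translate of a mirror through the origin. This class is preserved by the reflections. In Steps 1 and 2, all segments lie on even mirrors, $\ell$ is even, and $Y_e$ refers to $\Bx(e,\ell)$.

Let $\mu$ be a $\Lambda$-invariant Gibbs measure. For long segments $e$ in a direction $d$, subadditivity and the Gibbs property show that the limits
\[
h_d:=\lim S(X_e)/|e|,\qquad s_d(\ell):=\lim S(X_e\mid Y_e)/|e|
\]
exist. The second is non-decreasing in $\ell$, with a limit $s_d\le h_d$. The first two steps show that $s_d=h_d$.

We consider triangles with sides of order $L$, here an independent large parameter. We shorten their sides by a multiple of $\ell$, so that the boxes are disjoint. By (F1) this costs $O(\ell)$. A quantity is \emph{negligible} if its ratio to $L$ vanishes as $L\to\infty$ and then $\ell\to\infty$. For segments $e,f$ with disjoint boxes, put
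\[
J(f\mid e):=S(X_f\mid Y_e)-S(X_f\mid Y_f)=I(X_f:Y_f\mid Y_e).
\]
Given $Y_e$, this bounds the information that $X_f$ carries about everything outside its box.

\medskip\noindent\textsc{Step 1: $J(f\mid e)$ is negligible for any two sides $e,f$ of a triangle.}
Consider the grid generated by the triangle. Each family of parallel grid lines has entropy at most $s_d$ per unit length. To see this, reveal a very sparse subfamily first, and then the other lines by repeated bisection, each conditioned on its two nearest revealed neighbours. Decompose the partition function of a large region along the grid, and use (F2). Averaging over the six or eight triangles $T$ in a period, we get
\begin{equation}\label{eq:A1}
\operatorname*{avg}_T\Big(\E\log Z_T+\tfrac12\sum_{k\subset\partial T}s_{d(k)}|k|\Big)\ge-C,
\end{equation}
where $k$ runs over the sides of $T$.

Now fix a triangle $T$ with sides $e,f,g$, and build a trial law on its grid. Fix one value of $Y_e$. At each grid vertex of the type opposite to $e$, sample an independent copy of $(Y_f,Y_g)$ given $Y_e$. Every edge of the type of $f$ or $g$ has exactly one such endpoint. Given these variables, sample all edges independently, each with the conditional law of $X_e$, $X_f$ or $X_g$ given the relevant $Y$.

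The boundary of each triangle then has the law of the boundary of $T$ given $Y_e$. Each of the chosen vertices, which lies in at most eight triangles, contributes extra entropy equal to the information between its pair $(Y_f,Y_g)$ and its incident edges. Averaged over $Y_e$, this is at least $J(f\mid e)$. By (F1)--(F3),
\begin{equation}\label{eq:A2}
\E\log Z_T+\tfrac12\sum_{k\subset\partial T}S(X_k\mid Y_k)+\tfrac18J(f\mid e)\le C\ell .
\end{equation}
This holds for each triangle in the period, and $S(X_k\mid Y_k)-s_{d(k)}|k|$ is negligible. Comparing~\eqref{eq:A1} with~\eqref{eq:A2} proves the claim.

\medskip\noindent\textsc{Step 2: $s_d=h_d$.}
Let $f^+$ and $f^-$ be the two long sides of the boundary of $\Bx(f,\ell)$. For a further segment $g$,
\[
S(X_g\mid Y_e)\le S(X_g\mid Y_f)+I(X_g:Y_f\mid Y_e),
\]
and the chain rule bounds the last term by $J(f^+\mid e)+J(f^-\mid e)+O(\ell)$. Hence
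\[
J(g\mid e)\le J(g\mid f)+J(f^+\mid e)+J(f^-\mid e)+O(\ell).
\]
Step 1 also applies to triangles whose sides are shifted by bounded multiples of $\ell$. By induction along a chain of adjacent triangles, $J(g\mid e)$ is therefore negligible for every other grid edge $g$ within a bounded number of steps of $e$, and for its shifts.

Take $K$ consecutive such edges $g_1,\dots,g_K$ on a line of direction $d$ away from $e$, with union $g$. Up to negligible terms,
\[
I(X_g:Y_e)\ge S(X_g)-\sum_iS(X_{g_i}\mid Y_e)\ge(h_d-s_d)|g|\ge cK(h_d-s_d)L .
\]
By (F1), the left-hand side is at most $CL$. As $K$ is arbitrary, $s_d=h_d$.

\medskip\noindent\textsc{Step 3: arbitrary measures.}
Suppose that Lemma~\ref{lem:info} fails. Then there are $\delta>0$, segments $e$ of a fixed direction with lengths $m\to\infty$, and measures with the Gibbs property in $\Bx(e,m)$ for which $I(X_e:Y_e)\ge\delta m$.

Consider the two strips of height $\sqrt m$ directly above and below $e$. For each strip, average the measure over the $\Lambda$-translations which bring its points to the origin. Local densities are uniformly bounded, so along a subsequence these averages converge weak-$*$ to $\Lambda$-invariant Gibbs measures $\mu^+$ and $\mu^-$.

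Let $\delta'>0$. By Step 2 there are $\ell$ and $m_0\ge1/\delta'$ such that an even segment $w$ of length $m_0$, with box $\Bx(w,\ell)$, satisfies $I(X_w:Y_w)\le\delta'm_0$ under both limits. The entropy $S(X_w)$ is concave and upper semicontinuous in the measure. The entropy $S(X_w\mid Y_w)$ is the expectation of a bounded local function. So, for large $m$, the average of $I(X_w:Y_w)$ over the positions of $w$ in either strip is at most $2\delta'm_0$.

Each strip thus contains a segment $e^\pm$ facing $e$ which is covered, apart from $C\delta'm$ sites, by such windows with disjoint boxes and total information at most $C\delta'm$. The windows are independent given the spins outside their boxes. Hence $I(X_{e^+},X_{e^-}:Y_e)\le C\delta'm$.

Together with $O(\sqrt m)$ further sites, $e^+$ and $e^-$ separate $e$ from the boundary of $\Bx(e,m)$. By the Gibbs property and (F1),
\[
I(X_e:Y_e)\le C\delta'm+C\sqrt m .
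\]
For small $\delta'$ this is a contradiction. \qed

\begin{thebibliography}{99}
\bibitem{Aiz} M.~Aizenman, \emph{Translation invariance and instability of phase coexistence in the two dimensional Ising system}, Comm. Math. Phys. \textbf{73} (1980).
\bibitem{BLM} S.~Boucheron, G.~Lugosi and P.~Massart, \emph{Concentration inequalities}, Oxford University Press, 2013.
\bibitem{BFL} J.~Bricmont, J.-R.~Fontaine and L.~J.~Landau, \emph{On the uniqueness of the equilibrium state for plane rotators}, Comm. Math. Phys. \textbf{56} (1977).
\bibitem{Car} T.~K.~Carne, \emph{A transmutation formula for Markov chains}, Bull. Sci. Math. \textbf{109} (1985).
\bibitem{CDIV} L.~Coquille, H.~Duminil-Copin, D.~Ioffe and Y.~Velenik, \emph{On the Gibbs states of the noncritical Potts model on $\Z^2$}, Probab. Theory Related Fields \textbf{158} (2014).
\bibitem{DHY} J.~Ding, F.~Huang and P.~Yang, \emph{Exponential decay for the two-dimensional Heisenberg model}, arXiv:2611.04908.
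\bibitem{Dob} R.~L.~Dobrushin, \emph{Gibbs state describing coexistence of phases for a three-dimensional Ising model}, Theory Probab. Appl. \textbf{17} (1972).
\bibitem{DS75} R.~L.~Dobrushin and S.~B.~Shlosman, \emph{Absence of breakdown of continuous symmetry in two-dimensional models of statistical physics}, Comm. Math. Phys. \textbf{42} (1975).
\bibitem{DS85} R.~L.~Dobrushin and S.~B.~Shlosman, \emph{The problem of translation invariance of Gibbs states at low temperatures}, Soviet Sci. Rev. Sect. C \textbf{5} (1985).
\bibitem{DPSS} H.~Duminil-Copin, R.~Peled, W.~Samotij and Y.~Spinka, \emph{Exponential decay of loop lengths in the loop $O(n)$ model with large $n$}, Comm. Math. Phys. \textbf{349} (2017); arXiv:1412.8326.
\bibitem{FILS} J.~Fr\"ohlich, R.~Israel, E.~H.~Lieb and B.~Simon, \emph{Phase transitions and reflection positivity. I}, Comm. Math. Phys. \textbf{62} (1978).
\bibitem{Geo} H.-O.~Georgii, \emph{Gibbs measures and phase transitions}, second edition, de Gruyter, 2011.
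\bibitem{GH} H.-O.~Georgii and Y.~Higuchi, \emph{Percolation and number of phases in the two-dimensional Ising model}, J. Math. Phys. \textbf{41} (2000).
\bibitem{GHZ} A.~Glazman, M.~Harel and N.~Zelesko, \emph{Planar percolation and the loop $O(n)$ model}, arXiv:2508.20917.
\bibitem{GM21} A.~Glazman and I.~Manolescu, \emph{Uniform Lipschitz functions on the triangular lattice have logarithmic variations}, Comm. Math. Phys. \textbf{381} (2021).
\bibitem{GM23} A.~Glazman and I.~Manolescu, \emph{Structure of Gibbs measures for planar FK-percolation and Potts models}, Probab. Math. Phys. \textbf{4} (2023).
\bibitem{Hig} Y.~Higuchi, \emph{On the absence of non-translation invariant Gibbs states for the two-dimensional Ising model}, Random fields (Esztergom, 1979), North-Holland, 1981.
\bibitem{Kes} H.~Kesten, \emph{On the number of self-avoiding walks}, J. Math. Phys. \textbf{4} (1963).
\bibitem{Nie} B.~Nienhuis, \emph{Locus of the tricritical transition in a two-dimensional $q$-state Potts model}, Physica A \textbf{177} (1991).
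\bibitem{OAI} OpenAI, \emph{Exponential decay in two-dimensional classical $O(n)$ models}, preprint, github.com/openai/math, 2026.
\bibitem{Sag} M.~Sa\u{g}lam, \emph{Near log-convexity of measured heat in (discrete) time and consequences}, Proc. 59th IEEE FOCS, 2018.
\bibitem{Thu} W.~P.~Thurston, \emph{Conway's tiling groups}, Amer. Math. Monthly \textbf{97} (1990).
\end{thebibliography}

\end{document}
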